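\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\CI{C^\infty}
\newcommand\pa{\partial}
\newcommand\ep{\varepsilon}
\newcommand\cS{\mathcal{S}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cM{\mathcal{M}}
\newcommand\cR{\mathcal{R}}
\newcommand\Op{\operatorname{Op}}
\newcommand\re{\operatorname{Re}}
\newcommand\Hess{\operatorname{Hess}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem*{thm*}{Theorem}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

\title{Smooth local isometric embedding in the Janet dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that every smooth Riemannian manifold of dimension $n\ge4$ admits, near each point, a smooth isometric embedding into Euclidean space of dimension $n(n+1)/2$. No assumption is made on the curvature. We invert the linearized system by a Feynman parametrix away from the singular points of its characteristic variety, and we reach the singular points through quadratic interactions of waves.
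\end{abstract}

\maketitle

\section{Introduction}

In this paper we adapt the approach of Gell-Redman, Haber and Vasy to the Feynman propagator \cite{GHV} to the local isometric embedding problem. Given a Riemannian metric $g$ near $0\in\RR^n$, one looks for a map $f$ into $\RR^N$ with
\[
\pa_if\cdot\pa_jf=g_{ij}.
\]
This system is determined when $N=n(n+1)/2$, the \emph{Janet dimension}. Schl\"afli \cite{Schlafli} conjectured that this dimension always suffices, and Janet \cite{Janet} and Cartan \cite{Cartan} proved it for real analytic metrics. We settle the smooth problem in all dimensions $n\ge4$.

\begin{thm*}[See Theorem~\ref{thm:main}]
Let $(M,g)$ be a $\CI$ Riemannian manifold of dimension $n\ge4$. Every point of $M$ has a neighborhood which admits a $\CI$ isometric embedding into $\RR^{n(n+1)/2}$.
\end{thm*}

For a generic metric no smaller dimension is possible \cite{GR}.

To explain the difficulty, recall that the linearized equation reduces to a real first order $n\times n$ system $PY=h$, which in general is neither elliptic nor hyperbolic. Two ideas of \cite{GHV} apply to it. The first is to select an inverse by an order function on phase space which is monotone along the Hamilton flow. For the Feynman choice one propagates forward along the flow on the whole characteristic set, so \emph{no time orientation is needed}. The second, from \cite[Section~5]{GHV}, is to treat a nonlinear problem by finding where sums of frequencies can lie, and arranging that products stay out of the directions in which they would do harm. We use semiclassical versions of both. As our problem is local, we do not need the radial point estimates or the Wick rotation of \cite{GHV}.

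The Hamilton flow is of no use at the singular set $\cS$ of the characteristic variety, and we do not solve the linear equation there. Instead we add to the embedding small waves which solve $PY=0$ to high order, with frequencies on finitely many short arcs. Modulating these waves changes the induced metric, to leading order, by a superposition of tensors transported along rays. \emph{This superposition is microlocally onto the cokernel of $P$ at $\cS$.} The arcs are placed so that every rapidly oscillating product of at most four waves has frequency away from $\cS$, where the parametrix removes it. Waves of size $\ep$ then leave an error of size $\ep^5$, which is enough for an iteration that converges in $\CI$.

There has been much work on the smooth problem in low dimensions. For surfaces we refer to Lin \cite{Lin1,Lin2} and to the book of Han and Hong \cite{HH}. A recent preprint \cite{OpenAI} constructs a smooth metric on a surface with no smooth local isometric immersion into $\RR^3$, so the theorem does not extend to $n=2$. Bryant, Griffiths and Yang \cite{BGY} began the study of the characteristic variety for $n\ge3$. By their work and that of Nakamura and Maeda \cite{NM} and Goodman and Yang \cite{GY}, local embeddings exist for $n=3$ where the curvature is non-zero, and for $n=4$ under a genericity assumption. The last two papers already use parametrices of real principal type. See also \cite{CCSWY}, and Poole \cite{Poole} for cleanly vanishing curvature when $n=3$. In higher dimensions the obstacle has been the singular set, which is unavoidable for infinitely many $n$; see \cite{BGY} and Han and Khuri \cite{HK}. For arbitrary metrics, Nash's method \cite{Nash2} gives the dimension $n(n+1)/2+n$; see \cite{GR,Gromov} for this and for refinements. As far as we know, for $n\ge5$ the theorem was not known even for generic metrics. Our argument does not decide the remaining case, that of points of vanishing curvature when $n=3$.

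Several other ingredients have a history. Correcting a metric by the mean square of oscillations is due to Nash \cite{Nash1}, and the repeated adjustment of amplitudes to K\"all\'en \cite{Kallen}. That solutions of a wave equation produce a mean transported along rays is the backreaction studied by Burnett \cite{Burnett} and by Huneau and Luk \cite{HL}. Linearizing at an oscillating background in order to gain surjectivity resembles Coron's return method \cite{Coron}. The computation in Section~\ref{sec:means} is the usual one for restricted ray transforms, cf.\ \cite{GU}.

The paper is organized as follows. Section~\ref{sec:geometry} constructs a flat model embedding and the arcs in its characteristic variety. Section~\ref{sec:feynman} constructs the Feynman parametrix and the waves. In Section~\ref{sec:means} we use means of waves to treat the singular directions. In Section~\ref{sec:nonlinear} we study products of waves and solve the nonlinear problem.

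\section{Geometry and the linearized operator}\label{sec:geometry}

Throughout, $n\ge4$, $r=n(n-1)/2$ and $N=n+r$. We write $B_R$ for the closed ball of radius $R$ about $0$, $B=B_1$, and $g_E$ for the Euclidean metric on $\RR^n$. Let $du\cdot dv$ be the symmetric part of the tensor $\pa_iu\cdot\pa_jv$, and put $\Phi(f)=df\cdot df$. Then
\begin{equation}\label{eq:quadratic}
\Phi(f+u)=\Phi(f)+L_fu+du\cdot du,\qquad L_fu=2\,df\cdot du .
\end{equation}

\subsection{The model}
For a covector $\xi=(\xi_1,\dots,\xi_n)$ put $\xi_0=-\xi_1-\dots-\xi_n$. Let $\kappa_0=\kappa>1$ and $\kappa_1=\dots=\kappa_n=1$. The quadratic forms $\sigma_j=\xi_j^2-\kappa^{-2}\xi_0^2$, $1\le j\le n$, are a basis of
\[
\cQ=\Big\{\sum_{m=0}^nc_m\xi_m^2:\ \sum_{m=0}^n\kappa_m^2c_m=0\Big\}.
\]
Quadratic forms pair with symmetric tensors by $\langle\xi_i\xi_j,h\rangle=h_{ij}$. Define
\[
\pi_0h=\tfrac12\big(\langle\sigma_j,h\rangle\big)_{j=1}^n,\qquad
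A_0(\xi)v=\pi_0(\xi\otimes v+v\otimes\xi).
\]
The matrix $A_0(\xi)$ has entries $\xi_j\delta_{jk}+\kappa^{-2}\xi_0$, so
\begin{equation}\label{eq:p0}
p_0(\xi):=\det A_0(\xi)=\kappa^{-2}\xi_0\xi_1\cdots\xi_n\,F(\xi),\qquad
F(\xi)=\sum_{m=0}^n\frac{\kappa_m^2}{\xi_m}.
\end{equation}

\begin{lemma}\label{lem:model}
For a suitable non-integer $\kappa>1$ there is a real analytic map $f_*$ from a neighborhood of $0$ to $\RR^n\times\RR^r$ such that
\[
\Phi(f_*)=g_E,\qquad f_*(x)=\big(x,\tfrac12q_{ij}x^ix^j\big)+O(|x|^3),
\]
and the components $q^1,\dots,q^r$ of $q$ are a basis of $\ker\pi_0$.
\end{lemma}

\begin{proof}
We first solve the Gauss equations, using a functional of the kind introduced by Grigoriev \cite{Grigoriev}. Define a linear functional $G$ on quartic forms by reducing modulo $\xi_1^2=\dots=\xi_n^2=1$ and setting, for distinct positive indices,
\[
G(1)=1,\qquad G(\xi_i\xi_j)=m_2,\qquad G(\xi_i\xi_j\xi_k\xi_l)=m_4.
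\]
Here $m_2<0$ is small, and $m_4$ and $\kappa$ are given by
\[
1+2(n-2)m_2+\tbinom{n-2}{2}m_4=rm_2^2,\qquad\kappa^2=n+2rm_2.
\]
The form $\xi_0^2-\kappa^2\xi_1^2$ reduces to $2(\sum_{i<j}\xi_i\xi_j-rm_2)$. By the choice of $m_4$, it follows that $\cQ$ lies in the kernel of the bilinear form $G(\sigma\sigma')$ on quadratic forms. A complement of $\cQ$ is the $G$-orthogonal sum of $\RR\xi_1^2$, on which the form is positive, and of $\{\sum_{i<j}c_{ij}\xi_i\xi_j:\sum c_{ij}=0\}$. On the latter space the form has the two eigenvalues
\[
1+(n-4)m_2-(n-3)m_4,\qquad 1-2m_2+m_4,
\]
corresponding to $c_{ij}=c_i+c_j$ and to arrays with zero row sums. At $m_2=0$ the first is positive. The second is non-negative there and has negative derivative in $m_2$. Thus for small $m_2<0$ the form is positive semidefinite with kernel exactly $\cQ$, and $\kappa$ is not an integer.

Diagonalizing gives a basis $q^1,\dots,q^r$ of $\ker\pi_0$ with $q_{ij}\cdot q_{kl}=G(\xi_i\xi_j\xi_k\xi_l)$. This is symmetric in all four indices, so $q$ solves the Gauss equations with zero curvature.

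We now use the Cartan--Janet theorem in the form proved in \cite[Chapter~III, \S3]{BCGGG}. Suppose that $q$ solves the Gauss equations of an analytic metric at a point, and that in some orthonormal frame the vectors $q_{ij}$, $i\le j<n$, are linearly independent. Then $q$ is the second fundamental form at that point of an analytic local isometric embedding. To check the hypothesis, take $\xi$ with $p_0(\xi)\ne0$. An element of $\ker\pi_0$ which vanishes on the hyperplane $\ker\xi$ equals $\xi\otimes v+v\otimes\xi$ with $A_0(\xi)v=0$, so it is zero. Hence the $q^\alpha$ restrict to a basis of the symmetric tensors on $\ker\xi$, as required.
\end{proof}

For a three element set $I\subset\{0,\dots,n\}$ let $\cS_I=\{\xi:\xi_m=0\text{ for }m\in I\}$, a subspace of dimension $n-3$. Put $\cS=\bigcup_I\cS_I$. We claim that
\begin{equation}\label{eq:simple}
dp_0\ne0\quad\text{on }\RR^n\setminus\cS.
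\end{equation}
By Euler's identity it suffices to consider zeros of $p_0$. If no $\xi_m$ vanishes, $dp_0=0$ would force $\kappa_m^2/\xi_m^2$ to be independent of $m$. Then $\sum\pm\kappa_m=0$, which is impossible as $\kappa$ is not an integer. If exactly one $\xi_m$ vanishes, then $p_0\ne0$. If exactly $\xi_i$ and $\xi_j$ vanish, $dp_0$ is a non-zero multiple of $\kappa_i^2d\xi_j+\kappa_j^2d\xi_i$. This proves \eqref{eq:simple}.

\subsection{Arcs of characteristic covectors}
In the next lemma, (i) will give surjectivity at $\cS$, and (ii)--(iv) will control products of waves.

\begin{lemma}\label{lem:arcs}
There are finitely many smooth arcs $\zeta_a(t)$ in $\{p_0=0\}\setminus\cS$ such that, with $X_a(t)=dp_0(\zeta_a(t))$, the following hold at $t=0$.
\begin{enumerate}
\item For $0\ne\eta\in\cS$, the space $\RR^n$ is spanned by the range of $A_0(\eta)$ together with the vectors $\pi_0(\zeta_a\otimes\zeta_a)$ for which $X_a\cdot\eta=0$ and $X_a'\cdot\eta\ne0$.
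\item $p_0(\sum m_a\zeta_a)\ne0$ if the $m_a$ are integers, $\sum|m_a|\le4$, and at least two of them are non-zero.
\item $p_0(\zeta_a')\ne0$, $X_a\cdot\zeta_a''\ne0$, and $X_a\cdot\zeta_b'\ne0$ for $b\ne a$.
\item No non-trivial linear combination of $\zeta_a'$ and $\zeta_a''$, or of $\zeta_a'$ and $\zeta_b'$ with $b\ne a$, lies in $\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $I=\{i,j,k\}$ with a distinguished element $k$, and let $S=\sum_{m\notin I}\kappa_m$. For large $T$ consider the covector
\[
\xi_m=\kappa_m\ \ (m\notin I),\qquad\xi_i=T,\qquad\xi_j=-T-c,\qquad\xi_k=c-S.
\]
By the implicit function theorem in $1/T$, the equation $F(\xi)=0$ has a solution $c=c(T)$ tending to $S-\kappa_k^2/S$. This limit is non-zero, because $S\ge2$, and because $S$ is an integer when $k=0$.

The tangent hyperplane to $\{p_0=0\}$ at $\xi=\xi(T)$ is
\[
\Theta_\xi=\Big\{\theta:\ \sum_{m\in I}\big(\kappa_m^2\xi_m^{-2}-1\big)\theta_m=0\Big\}\supset\cS_I.
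\]
On $\Theta_\xi$ the Hessian of $p_0$ is a non-zero multiple of that of $F$, and for $\eta\in\cS_I$ we have $\Hess F(\theta,\eta)=2\sum_{m\notin I}\theta_m\eta_m/\kappa_m$. The numbers $\kappa_m^2\xi_m^{-2}$, $m\in I$, are not all equal. So the components $\theta_m$, $m\notin I$, of an element of $\Theta_\xi$ can be prescribed freely, and
\begin{equation}\label{eq:onto}
\Theta_\xi\ni\theta\mapsto\Hess p_0(\theta,\cdot)\in\cS_I^*\quad\text{is onto.}
\end{equation}

Let $\xi'$ be a fixed zero of $p_0$ with no vanishing component. For large $T$ we have two further properties. First, $p_0$ is not identically zero on the span of $\xi$ and $\xi'$. Indeed, only the terms $i$ and $j$ of $z\mapsto F(\xi'+z\xi)$ have poles near $z=0$, and their residues have the non-zero sum $\kappa_i^2/T-\kappa_j^2/(T+c)$. Second, $\Theta_\xi\ne\Theta_{\xi'}$. Indeed, the ratio of the coefficients of $\theta_i$ and $\theta_j$ in the equation of $\Theta_\xi$ tends to $1$ and is different from $1$.

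Let $a$ run over the triples $(I,k,l)$ with $k\in I$ and $1\le l\le n-3$. Choose points $\xi^a=\xi(T_a)$ one after another, with $T_a$ so large that these two properties hold with respect to all earlier points. Put $\zeta_a(0)=K_a\xi^a$. Then (ii) holds for generic $K_a>0$.

Next choose $\zeta_a'(0)$ generically in $\Theta_{\xi^a}$, and $\zeta_a''(0)$ generically in the affine hyperplane $X_a\cdot\zeta_a''=-\Hess p_0(\zeta_a',\zeta_a')$. There is an arc in $\{p_0=0\}$ with this $2$-jet. By \eqref{eq:onto} neither $\Hess p_0$ nor $p_0$ vanishes identically on $\Theta_{\xi^a}$, and these hyperplanes are distinct, so (iii) holds. An affine hyperplane projects onto a set of dimension at least two in each three-dimensional quotient $\RR^n/\cS_I$. Hence each pair in (iv) has independent images in all these quotients, which gives (iv). Also, by \eqref{eq:onto}, for fixed $(I,k)$ the $n-3$ functionals $X_a'(0)$ restrict to a basis of $\cS_I^*$.

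To prove (i), suppose that $\sigma=\sum c_m\xi_m^2\in\cQ$ annihilates the space in question. Annihilating the range of $A_0(\eta)$ means that $c_m\eta_m$ is independent of $m$. Some $\eta_m$ vanishes, so $c_m=0$ whenever $\eta_m\ne0$. Let $I$ be any triple with $\eta\in\cS_I$. For each $k\in I$ there is $a=(I,k,l)$ with $X_a\cdot\eta=0$ and $X_a'\cdot\eta\ne0$. For this $a$,
\[
0=\sigma(\xi^a)=\sum_{m\in I}c_m\big((\xi^a_m)^2-\kappa_m^2\big).
\]
After division by $T_a^2$, the coefficients of these three equations are as close as we like to $(0,1,1)$, $(1,0,1)$ and $(1,1,0)$. So $c_m=0$ for $m\in I$, and $\sigma=0$.
\end{proof}

\subsection{The reduced system}
Fix a linear right inverse $\iota$ of $\pi_0$. For small $\rho>0$ put $f_0(x)=\rho^{-1}f_*(\rho x)$, so that $\Phi(f_0)=g_E$. For $f$ close to $f_0$, the linear map
\[
(u,e)\mapsto\big(\pa_if\cdot u,\ 2\pa_i\pa_jf\cdot u+(\iota e)_{ij}\big),\qquad u\in\RR^N,\ e\in\RR^n,
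\]
is invertible at each point of $B_2$. Indeed, for $f=f_0$ and $u=(u',\rho^{-1}u'')$, it converges as $\rho\to0$ to the invertible map
\[
(u',u'',e)\mapsto\big(u_i'+x^jq_{ij}\cdot u'',\ 2q_{ij}\cdot u''+(\iota e)_{ij}\big).
\]
Given a one-form $Y$ and a symmetric tensor $h$, apply the inverse to $(Y_i,\ \pa_iY_j+\pa_jY_i-h_{ij})$. Write the result as $u=UY+Vh$, $e=PY-\pi h$. Here $U$ and $P$ are real first order operators, $V$ and $\pi$ have order zero, and
\begin{equation}\label{eq:reduction}
L_f(UY+Vh)=h+\iota(PY-\pi h).
\end{equation}
For $f=f_0$ and $\rho\to0$, the coefficients of $P$, $\pi$ and $\rho U$ converge in $\CI(B_2)$ to those of $P_0=A_0(\pa)$, $\pi_0$ and a constant coefficient operator $U_0(\pa)$. If $A_0(\xi)v=0$ with $\xi,v\ne0$, then $U_0(\xi)v\ne0$, since $\xi\otimes v+v\otimes\xi\ne0$. We multiply $P-P_0$, $\pi-\pi_0$ and $\rho U-U_0$ by a cutoff supported in $B_2$ and equal to $1$ near $B$. The operators are then defined on $\RR^n$, and \eqref{eq:reduction} holds on $B$.

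Fix a large integer $k_0$ depending only on $n$. We call $f=f_0+v$ \emph{$\mu$-admissible} if $v$ has Fourier support in $\{|\xi|\le\mu\}$ and $\|v\|_{C^{k_0+2}(\RR^n)}\le c_1$. Given $c_0>0$, we can choose $\rho$ and then $c_1$ so that, for such $f$, each coefficient $c$ of the three differences satisfies
\begin{equation}\label{eq:coefficients}
\|c\|_{C^{k_0}}\le c_0,\qquad\|c\|_{C^{k_0+m}}\le C_m\mu^m\quad(m\ge1).
\end{equation}
Let $A(x,\pa)$ be the principal part of $P$, and $p=\det A(x,\xi)$.

Let $H_a$ be the hyperplane through $0$ orthogonal to $X_a(0)$. For $|t|\le3\tau$, with $\tau$ and $c_0$ small, the method of characteristics gives a solution $\phi_{a,t}$ on $B_4$ of
\[
p(x,d\phi_{a,t})=0,\qquad\phi_{a,t}=\zeta_a(t)\cdot x\ \text{ on }H_a,
\]
with $d\phi_{a,t}$ close to $\zeta_a(t)$. Its \emph{rays} are the integral curves of $\pa_\xi p(x,d\phi_{a,t})$. Let $y_{a,t}(x)$ be the point where the ray through $x\in B_3$ meets $H_a$. As functions of $(x,t)$, $\phi_{a,t}$ and $y_{a,t}$ are $O(c_0)$ close in $C^{k_0-2}$ to $\zeta_a(t)\cdot x$ and to the linear projection along $X_a(t)$. Their $C^{k_0-2+m}$ norms are $O(\mu^m)$, by \eqref{eq:coefficients} and the tame estimates for flows, compositions and inverses \cite{Hamilton}.

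Finitely many smallness conditions on $\tau$ and $c_0$ will appear. We fix $\tau$ first, then $c_0$, then $\rho$ and $c_1$. All estimates are uniform in $\mu$ and in $\mu$-admissible $f$. We write
\[
b=O_\nu(K)\quad\text{if}\quad|\pa^\gamma b|\le C_\gamma K\nu^{|\gamma|}\ \text{ for every }\gamma.
\]
We also fix an extension operator $E$ from functions on $B$ to functions supported in $B_2$, bounded on all $C^m$ and $H^m$ \cite{Seeley}. Finally, $S_\mu=\varsigma(D/\mu)$, where $\varsigma\in\CI_c(B)$ is real, even, and equal to $1$ near $0$.

\section{Mapping properties of the Feynman parametrix}\label{sec:feynman}

The main result of this section inverts $P$ away from $\cS$. It is important that the smallness condition does not depend on the accuracy required.

\begin{prop}\label{prop:feynman}
Let $\beta\in\CI_c(\RR^n\setminus\cS)$. There is $c_0>0$ with the following property. Let $0\le\delta<1$ and $\Lambda\ge2$, and let $P$ be a real first order system on $\RR^n$ such that the coefficients $c$ of $P-P_0$ satisfy
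\[
\|c\|_{C^2}\le c_0,\qquad\|c\|_{C^{2+m}}\le C_m\Lambda^{\delta m}.
\]
Then there is a linear map $h\mapsto Y$, defined for $h\in L^2$ supported in $B_2$, such that for all $m$
\[
\|Y\|_{H^m}\le C_m'\Lambda^m\|h\|_{L^2},\qquad
\|PY-\beta(D/\Lambda)h\|_{L^2(B)}\le C_m'\Lambda^{-m}\|h\|_{L^2}.
\]
\end{prop}

\begin{proof}
Put $\hbar=1/\Lambda$. We use the semiclassical calculus for symbols whose $x$-derivatives each cost $\hbar^{-\delta}$. Each term in an expansion gains $\hbar^{1-\delta}$, and so does the sharp G\aa rding inequality \cite[Sections~18.5--18.6]{Hormander}. The operator
\[
Q=-i\hbar P\circ\Op_\hbar(\operatorname{adj}A)
\]
has the real scalar principal symbol $p$. For bounded $\xi$ the rest of its symbol is $O(\hbar)$ in this class.

By a partition of unity we may assume that $\beta$ is supported in $\{|\xi-\eta|<R\}$, where $R$ is small and $X=dp_0(\eta)\ne0$, see \eqref{eq:simple}. Let $\ell$ be the first order Taylor polynomial of $p_0$ at $\eta$. Take a cutoff $\psi(\xi)$ at scale $R$, equal to $1$ for $|\xi-\eta|\le4R$, and put
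\[
\tilde Q=\ell(\hbar D)+\psi(\hbar D)\big(Q-\ell(\hbar D)\big)\psi(\hbar D),\qquad
\tilde p=\ell+\psi^2(p-\ell).
\]
If $R$ and then $c_0$ are small, we have everywhere
\begin{equation}\label{eq:flow}
|\pa_\xi\tilde p-X|\le|X|/2,\qquad|\pa_x\tilde p|\le Cc_0.
\end{equation}
Since $\tilde Q-\tilde Q^*=O(\hbar)$ on $L^2$, the function
\[
h(t)=e^{-it\tilde Q/\hbar}\beta(\hbar D)h,\qquad0\le t\le T=10/|X|,
\]
has norm at most $C\|h\|$.

We locate $h(t)$ by two order functions. Let $\theta$ be smooth and non-decreasing, with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. Set
\[
\mathsf m_1=\theta\Big(\frac{|\xi-\eta|^2}{R^2}-1-\frac tT\Big),\qquad
\mathsf m_2=\theta\Big(\frac{t|X|}2-3-\frac{x\cdot X}{|X|}\Big).
\]
By \eqref{eq:flow}, for small $c_0$ both are non-increasing along the Hamilton flow:
\begin{equation}\label{eq:monotone}
(\pa_t+H_{\tilde p})\mathsf m_j\le0.
\end{equation}
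Fix any $K$, and let $\Gamma=K\log\Lambda$ and $W=\Op_\hbar(e^{\Gamma\mathsf m_j})$. This is a Fourier multiplier or a multiplication operator, so $W^{-1}=\Op_\hbar(e^{-\Gamma\mathsf m_j})$. In every term of the expansion of $W\tilde QW^{-1}$ the exponentials cancel, and a remainder of high enough order is $O(\hbar)$. Two derivatives of $\tilde p$ cost nothing, so
\[
W\tilde QW^{-1}=\tilde Q+i\hbar\Gamma\Op_\hbar(H_{\tilde p}\mathsf m_j)+O_{L^2\to L^2}(\hbar).
\]
Using \eqref{eq:monotone} and the sharp G\aa rding inequality we obtain, for $w=Wh(t)$,
\[
\frac d{dt}\|w\|^2\le2\Gamma\re\big\langle\Op_\hbar\big((\pa_t+H_{\tilde p})\mathsf m_j\big)w,w\big\rangle+C_K\|w\|^2\le C_K'\|w\|^2.
\]
At $t=0$, $\mathsf m_1$ vanishes on the support of $\beta$, and $\mathsf m_2$ vanishes on $B_3$, outside which $\beta(\hbar D)h$ is $O(\hbar^\infty)\|h\|$. Hence $\|Wh(t)\|\le C_K\|h\|$. As $K$ is arbitrary, $h(t)$ is $O(\hbar^\infty)\|h\|$ at frequencies with $|\xi-\eta|\ge2R$, and $h(T)$ is $O(\hbar^\infty)\|h\|$ on $B$.

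Let $\psi_1=1$ on $\{|\xi-\eta|\le2R\}$, with support in $\{|\xi-\eta|<3R\}$, and define
\[
Y=\Op_\hbar(\operatorname{adj}A)\,\psi_1(\hbar D)\int_0^Th(t)\,dt.
\]
The bounds on $Y$ are immediate. Modulo $O(\hbar^\infty)\|h\|$ we have
\[
PY=\frac i\hbar\tilde Q\int_0^Th(t)\,dt=\beta(\hbar D)h-h(T),
\]
which completes the proof.
\end{proof}

When the right hand side oscillates with one of the phases $\phi=\phi_{a,t}$, propagation along the flow can be made explicit. From now on $k$ is a large integer, and
\begin{equation}\label{eq:parameters}
\ep=\mu^{-k},\qquad\lambda=\mu^{7/3},\qquad J=\mu^{7/6},\qquad\mu\le\nu\le\mu^{1.01}.
\end{equation}
Multiplicative constants may depend on $k$, but \emph{an exponent written as $C$ never does}. Put $M=20k$, so that $(\nu^2/\lambda)^M\le\ep^6$.

By \eqref{eq:simple}, the matrix $A=A(x,d\phi)$ has corank one. Let $v$ and $\sigma$ be unit vectors spanning its kernel and that of its transpose. To solve $PY=e^{i\lambda\phi}b$ we set
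\begin{equation}\label{eq:wkb}
Y=e^{i\lambda\phi}\sum_{j=0}^M(i\lambda)^{-j}Y_j,\qquad AY_0=0,\qquad AY_{j+1}+PY_j=\delta_{j0}b.
\end{equation}
The last equation determines the part of $Y_{j+1}$ orthogonal to $v$, provided that $\sigma\cdot(PY_j-\delta_{j0}b)=0$. Since $\operatorname{adj}A$ is a non-zero multiple of $v\otimes\sigma$, this condition is a linear ordinary differential equation along the rays for $v\cdot Y_j$. We solve it with initial value a given function $s$ on $H_a$ when $j=0$, and with initial value zero when $j\ge1$. Then
\begin{equation}\label{eq:wkb-error}
PY-e^{i\lambda\phi}b=(i\lambda)^{-M}e^{i\lambda\phi}PY_M.
\end{equation}
The recursion has real coefficients, which are $O_\mu(1)$, and each step uses two derivatives. So if $s,b=O_\nu(K)$, then $Y_j=O_\nu(K\nu^{2j})$. The same holds with $2\lambda$ or $3\lambda$ in place of $\lambda$.

\section{Means of waves (the singular directions)}\label{sec:means}

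We say that a function has \emph{weight $w$ and bandwidth $\nu$} if it is $O_\nu(\ep^w\mu^C)$. It is \emph{negligible} if its supremum on $B$ is $O(\ep^5\mu^C)$. We also use the norms
\[
\|h\|_{m,\nu}=\sum_{|\gamma|\le m}\nu^{-|\gamma|}\|\pa^\gamma h\|_{L^2}.
\]
These are taken in all the variables on which the function depends, with $x\in B$, $y\in H_a\cap B_3$ and $|t|<\tau$.

Let $s=(s_a(y,t))$ be a family of real functions. Take $Y$ as in \eqref{eq:wkb}, with $b=0$ and initial value $s_a(\cdot,t)$, and define the \emph{wave}
\[
W_{a,t}[s]=(i\lambda)^{-2}\rho\,UY.
\]
Its differential has the form
\begin{equation}\label{eq:dW}
dW_{a,t}[s]=e^{i\lambda\phi_{a,t}}\sum_{j=0}^{M+2}(i\lambda)^{-j}Z_j[s],\qquad
Z_0[s]=s_a(y_{a,t}(x),t)\,\mathbf n_a\otimes d\phi_{a,t}.
\end{equation}
Here the $Z_j[s]$ are real, and $\mathbf n_a(x,t)\in\RR^N$ is close to $U_0(\zeta_a(t))v\ne0$. Integration along rays is bounded on $L^2$, so the recursion also gives
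\begin{equation}\label{eq:Zj}
\|Z_j[s]\|_{m,\nu}\le C_{j,m}\nu^{2j}\|s\|_{m+2j,\nu}.
\end{equation}

We superpose the waves over the grid $t\in J^{-1}\mathbb Z$, $|t|<\tau$:
\[
u[s]=2J^{-1/2}\re\sum_{a,t}W_{a,t}[s].
\]
By \eqref{eq:reduction} and \eqref{eq:wkb-error},
\begin{equation}\label{eq:kernel}
|L_fu[s]|=O(\ep^{w+6}\mu^C)\quad\text{if $s$ has weight $w$ and bandwidth $\nu$.}
\end{equation}
Fix a real $\chi\in\CI_c((-\tau,\tau))$ with $\chi(0)=1$, and denote also by $\chi$ the family $s_a(y,t)=\chi(t)$. The terms of $du[\chi]\cdot du[s]$ in which the phases cancel add up to the \emph{mean}
\[
\cR[s]=2J^{-1}\re\sum_{a,t}dW_{a,t}[\chi]\cdot\overline{dW_{a,t}[s]}.
\]
Keeping only $Z_0$, replacing the sum in $t$ by an integral, and applying $\pi$, we are led to the operator
\[
\cM s(x)=\sum_a\int w_a(x,t)\,s_a(y_{a,t}(x),t)\,dt,\qquad
w_a=2\chi|\mathbf n_a|^2\,\pi(d\phi_{a,t}\otimes d\phi_{a,t}).
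\]

\begin{prop}\label{prop:onto}
If $c_0$ is small, there is a real linear map $h\mapsto(Y,s)$ such that $PY+\cM s=h$ on $B$ and, for all $m$,
\[
\|Y\|_{m,\nu}+\|s\|_{m,\nu}\le C_m\nu^{3/5}\|h\|_{m+1,\nu}.
\]
\end{prop}

\begin{proof}
We first work at one frequency scale. Let $\beta\in\CI_c(\RR^n\setminus0)$ and $\Lambda\ge2$, and let $h\in L^2$ be supported in $B_2$. We claim that there are $Y$ and $s$, linear in $h$, such that $e=PY+\cM s-\beta(D/\Lambda)h$ satisfies
\begin{equation}\label{eq:dyadic}
\begin{split}
\|Y\|_{L^2}+\Lambda^{-1/2}\|s\|_{L^2}+\Lambda\|e\|_{L^2}&\le C\|h\|_{L^2},\\
\|Y\|_{H^m}+\|s\|_{H^m}+\|e\|_{H^m}&\le C_m\Lambda^{n+1}(\Lambda+\mu)^m\|h\|_{L^2},
\end{split}
\end{equation}
where the constant in the first line is uniform for small $c_0$. We may use a partition of unity on $\beta$.

If $\beta$ is supported away from $\cS$, take $s=0$ and apply Proposition~\ref{prop:feynman} to the operator obtained by smoothing the coefficients of $P$ with $S_{\Lambda^{1/2}}$. The smoothing changes $PY$ by $O(\Lambda^{1-k_0/2})\|h\|$, so \eqref{eq:dyadic} holds.

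Now let $\beta$ be supported near a point $0\ne\eta_0\in\cS$. We use only those $a$ for which $X_a(0)\cdot\eta_0=0$ and $X_a'(0)\cdot\eta_0\ne0$. For $\omega\in H_a^*$, let $\eta_a(t,\omega)$ be the covector which restricts to $\omega$ and annihilates $X_a(t)$. By the choice of $a$, the map $\eta_a$ is a diffeomorphism near $(0,\eta_0|_{H_a})$, and sends this point to $\eta_0$. Let $b_a(t,\omega)$ be a cutoff to a small neighborhood of this point. For a scalar function $v_a$ supported in $B_3$ put
\[
s_a(y,t)=\Lambda^n\iint e^{i\Lambda\omega\cdot(y-y_{a,t}(x'))}b_a(t,\omega)\,v_a(x')\,dx'\,d\omega.
\]
The resulting contribution to $\cM s$ has the kernel
\[
\Lambda^n\iint e^{i\Lambda\omega\cdot(y_{a,t}(x)-y_{a,t}(x'))}w_a(x,t)\,b_a(t,\omega)\,dt\,d\omega.
\]
Write the phase as $\eta\cdot(x-x')$, with
\[
\eta=\int_0^1\omega\circ dy_{a,t}\big(x'+z(x-x')\big)\,dz.
\]
For $x,x'\in B_3$ the map $(t,\omega)\mapsto\eta$ is close to $\eta_a$, so we can use $\eta$ as the variable of integration. Thus $v_a\mapsto\cM s$ is a semiclassical pseudodifferential operator of order zero, with $\hbar=1/\Lambda$. Near $\eta_0$ its symbol is $w_a(x,t(x,\eta))$ times a factor bounded above and below. By Plancherel's theorem in $y$, the same change of variables writes $\Lambda^{-1}\|s_a\|_{L^2(H_a\times\RR)}^2$ as the quadratic form of another such operator. Hence $\|s_a\|_{L^2}\le C\Lambda^{1/2}\|v_a\|_{L^2}$.

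Let $T(x,\eta)$ be the principal symbol of
\[
(\tilde Y,(v_a))\mapsto\Lambda^{-1}P\tilde Y+\cM s.
\]
By Lemma~\ref{lem:arcs}(i), it is uniformly surjective for $x\in B_3$ and $\eta$ near $\eta_0$, if $c_0$ is small. Take $Y=\Lambda^{-1}\tilde Y$, where
\[
(\tilde Y,(v_a))=\Op_\hbar\big(\chi_1(x)\,T^*(TT^*)^{-1}\beta(\eta)\big)h
\]
and $\chi_1\in\CI_c(B_2)$ equals $1$ near $B$. The composition formula gives $\|e\|_{L^2(B)}\le C\Lambda^{-1}\|h\|$. These $L^2$ bounds use a number of derivatives of the symbols which depends only on $n$, and this fixes our choice of $k_0$. The second line of \eqref{eq:dyadic} follows by differentiating the integrals. This proves the claim.

Interpolating between the first line of \eqref{eq:dyadic} and the second at a much larger order, we get
\begin{equation}\label{eq:dyadic2}
\Lambda^{-3/5}\big(\|Y\|_{m,\nu}+\|s\|_{m,\nu}\big)+\Lambda^{1/2}\|e\|_{m,\nu}\le C_m(1+\Lambda/\nu)^m\|h\|_{L^2}.
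\end{equation}

Next we sum over scales. For $h$ on $B$, take a Littlewood--Paley decomposition $Eh=h_*+\sum_{\Lambda\ge\Lambda_0}h_\Lambda$ with $\Lambda$ dyadic. Apply the claim to $\chi_1h_\Lambda$, with $\beta=1$ on a large annulus. The difference $(1-\beta(D/\Lambda))\chi_1h_\Lambda$ is $O(\Lambda^{-\infty})\|h_\Lambda\|$, and we include it in $e$. For $h_*$ take $s=0$, and solve $P_0Y=\chi_1h_*$ by convolution with a fundamental solution of $P_0$, which exists by the Malgrange--Ehrenpreis theorem since $p_0\not\equiv0$. All derivatives of this $Y$ are bounded on $B$ by $\|h\|_{L^2}$, with constants depending on $\Lambda_0$.

Adding up, we obtain $Y$ and $s$ which obey the stated bound, by \eqref{eq:dyadic2}, and satisfy $PY+\cM s=h+Kh$, where
\[
\|Kh\|_{L^2}\le\big(C\Lambda_0^{-1}+C(\Lambda_0)c_0\big)\|h\|_{L^2}.
\]
Choose $\Lambda_0$ and then $c_0$ so that this factor is at most $1/2$. Splitting the sum of the errors at $\Lambda=R\nu$, with $R$ large depending on $m$, we also get from \eqref{eq:dyadic2} that
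\[
\|Kh\|_{m,\nu}\le\tfrac12\|h\|_{m,\nu}+C_m\|h\|_{L^2}.
\]
Hence $\|K^jh\|_{m,\nu}\le2^{-j}(1+2jC_m)\|h\|_{m,\nu}$, and $(1+K)^{-1}$ is bounded in every norm. Composing with it and taking real parts proves the proposition.
\end{proof}

We now return from $\cM$ to the true mean.

\begin{prop}\label{prop:slow}
Let $h$ be a real symmetric tensor of weight $w\ge0$ and bandwidth $\nu$. There are real $u_0$ and $s$, of weight $w$ and bandwidth $\nu$, such that $L_fu_0+\cR[s]-h$ is negligible.
\end{prop}

\begin{proof}
Let $\tilde\cR[s]$ be $\cR[s]$ with $J^{-1}\sum_t$ replaced by $\int dt$. Insert \eqref{eq:dW}. Since the $Z_j$ are real, \emph{the terms with an odd power of $\lambda^{-1}$ are imaginary and drop out}. By \eqref{eq:Zj} and the bound $Z_j[\chi]=O_\mu(\mu^{2j})$,
\[
\|\pi\tilde\cR[s]-\cM s\|_{m,\nu}\le C_m\nu^4\lambda^{-2}\|s\|_{m+2M+4,\nu}.
\]
By \eqref{eq:parameters}, $\nu^{4+3/5}\lambda^{-2}\le\mu^{-1/50}$. So each application of Proposition~\ref{prop:onto} reduces the error in the equation $PY+\pi\tilde\cR[s]=\pi h$ by a factor $\mu^{-1/50}$, at the cost of a fixed shift in $m$. The shift is harmless, because $h$ is controlled for all $m$. After $250k$ applications the error is negligible. By Sobolev embedding the resulting $Y$ and $s$ have weight $w$ and bandwidth $\nu$.

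The integrand of $\tilde\cR[s]$ has compact support and bandwidth $\nu$ in $t$, and $\nu/J\le\mu^{-1/10}$. By Poisson summation, $\cR[s]-\tilde\cR[s]$ is negligible. Take $u_0=UY+V(h-\tilde\cR[s])$ and use \eqref{eq:reduction}.
\end{proof}

Finally we record two properties of the mean square of the unmodulated waves,
\[
R_{\mu,k}(f)=\cR[\chi].
\]
The functions $Z_j[\chi]$ depend on $f$ but not on $\lambda$. Therefore
\begin{equation}\label{eq:R-bound}
R_{\mu',k'}(f)=O_\mu(1)\quad\text{if $f$ is $\mu$-admissible and $\mu'\ge\mu$.}
\end{equation}
Suppose in addition that $\|f-f_0\|_{C^{k_0+2}}\le c_1/2$, that $v$ has Fourier support in $\{|\xi|\le\mu\}$, and that $\|v\|_{L^\infty}\le\mu^{-k_0-3}$. Then for large $\mu$
\begin{equation}\label{eq:R-lip}
\|R_{\mu,k}(f+v)-R_{\mu,k}(f)\|_{L^\infty(B)}\le C\mu^{k_0+4}\|v\|_{L^\infty}.
\end{equation}
To see this, apply the construction to the admissible family $f+z\mu^{-k_0-3}v/\|v\|_{L^\infty}$, $0\le z\le1$, and treat $z$ as an additional variable. The derivative bounds hold jointly in $(x,z)$, so $\pa_zR_{\mu,k}=O(\mu)$.

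\section{Products of waves and the nonlinear problem}\label{sec:nonlinear}

In this section we prove the main result.

\begin{thm}\label{thm:main}
Let $n\ge4$, and let $g$ be a $\CI$ Riemannian metric near $0\in\RR^n$. There is a $\CI$ embedding $f$ of a neighborhood of $0$ into $\RR^{n(n+1)/2}$ with $\Phi(f)=g$.
\end{thm}

The proof is given at the end of the section. We first determine which products of waves can be removed by the linear theory.

\subsection{Multiplicative properties}
A \emph{term of degree $d$} is a function
\[
e^{i\lambda\Psi}b,\qquad\Psi=\sum_{j=1}^d\pm\phi_{a_j,t_j},
\]
with the $t_j$ in the grid. Its weight and its \emph{amplitude bandwidth} are the weight and bandwidth of $b$. Differentiating a term gives a term of the same kind. Degrees and weights add under multiplication. There are $O(\mu^C)$ phases of degree at most four, so summing over them does not change weights. Put $\nu_+=\nu\mu^{10^{-5}}$, and assume that $\nu_+\le\mu^{1.01}$.

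\begin{lemma}\label{lem:products}
Let $h=e^{i\lambda\Psi}b$ be a tensor valued term of degree $d\le4$, weight $w\ge0$ and amplitude bandwidth $\nu$. Then one of the following holds.
\begin{enumerate}
\item The function $h$ itself has weight $w$ and bandwidth $\nu_+$.
\item There is $u$ of weight $w$ and bandwidth $\lambda$ such that $L_fu-h$ is negligible. If $d\le3$, then $u$ is a term with phase $\Psi$, weight $w$ and amplitude bandwidth $\nu_+$.
\end{enumerate}
If $d=2$ and $\Psi$ is not of the form $\phi_{a,t}-\phi_{a,t}$, then \textup{(ii)} holds.
\end{lemma}

\begin{proof}
If $d=0$, (i) holds. Otherwise extend $b$ by $E$. By \eqref{eq:reduction}, for (ii) it suffices to solve $PY=e^{i\lambda\Psi}\pi b$ up to a negligible error.

We write $\psi_a^1$, resp.\ $\psi_a^2$, for any average of $\pa_t\phi_{a,t}$, resp.\ $\pa_t^2\phi_{a,t}$, with respect to a probability measure on $\{|t|\le3\tau\}$. Their differentials are $O_\mu(1)$, and are close to $\zeta_a'(0)$, resp.\ $\zeta_a''(0)$, when $\tau$ and $c_0$ are small. By Taylor's formula,
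\begin{equation}\label{eq:taylor}
\begin{split}
\phi_{a,t_1}-\phi_{a,t_2}&=(t_1-t_2)\psi_a^1,\\
\phi_{a,t_1}+\dots+\phi_{a,t_m}&=m\phi_{a,\bar t}+\tfrac12\textstyle\sum_j(t_j-\bar t)^2\,\psi_a^2,\\
\phi_{a,t_1}+\phi_{a,t_2}-\phi_{a,t_3}&=\phi_{a,t_1+t_2-t_3}-(t_1-t_3)(t_2-t_3)\psi_a^2,
\end{split}
\end{equation}
where $\bar t$ is the mean of $t_1,\dots,t_m$. Let $m_a$ be the sum of the signs with which the arc $a$ occurs in $\Psi$. Then $d\Psi$ is close to $\sum m_a\zeta_a(0)$.

\emph{Degree at most three.} Suppose first that
\begin{equation}\label{eq:nonresonant}
\mathcal N=\big(i\lambda A(x,d\Psi)\big)^{-1}=O_\mu(1/\nu_+).
\end{equation}
Then a long enough partial sum of $e^{i\lambda\Psi}\sum_j(-\mathcal NP)^j\mathcal N\pi b$ gives (ii), since each step gains $\nu/\nu_+$.

If at least two $m_a$ are non-zero, \eqref{eq:nonresonant} holds by Lemma~\ref{lem:arcs}(ii). If all $m_a$ vanish, then $d=2$ and $\Psi=(t_1-t_2)\psi_a^1$. For $t_1=t_2$ we have (i). Otherwise $\lambda|t_1-t_2|\ge\lambda/J\ge\nu_+$, and \eqref{eq:nonresonant} holds because $p_0(\zeta_a')\ne0$.

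In the remaining case exactly one $m_a=m$ is non-zero, and by complex conjugation we may assume $m>0$. By \eqref{eq:taylor},
\[
\Psi=m\phi_{a,t}+\alpha\psi,
\]
where $|t|\le3\tau$, $\alpha=O(\tau)$ is a constant, and $\psi$ is either $\psi_a^2$ or $\psi_b^1$ with $b\ne a$. Since $p(x,m\,d\phi_{a,t})=0$,
\[
p(x,d\Psi)=\alpha\int_0^1\pa_\xi p(x,m\,d\phi_{a,t}+z\alpha\,d\psi)\cdot d\psi\,dz.
\]
The integral is bounded away from zero by Lemma~\ref{lem:arcs}(iii). So \eqref{eq:nonresonant} holds if $\lambda|\alpha|\ge\nu_+$. If $\lambda|\alpha|<\nu_+$, then $e^{\pm i\lambda\alpha\psi}=O_{\nu_+}(1)$. We apply \eqref{eq:wkb} with frequency $m\lambda$, zero initial value and amplitude $e^{i\lambda\alpha\psi}\pi b$, and then factor $e^{i\lambda\Psi}$ out of the solution. This gives (ii).

\emph{Degree four.} If some $m_a$ is non-zero, put $\Lambda=\lambda$. The point $\sum m_a\zeta_a(0)$ is not in $\cS$, by Lemma~\ref{lem:arcs}(ii) and since $\zeta_a(0)\notin\cS$. If all $m_a$ vanish, \eqref{eq:taylor} gives
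\[
\Psi=\alpha_1\psi_a^1+\alpha_2\psi_b^1\ \ (b\ne a)\qquad\text{or}\qquad\Psi=\alpha_1\psi_a^1+\alpha_2\psi_a^2,
\]
and we put $\Lambda=\lambda(|\alpha_1|+|\alpha_2|)$. If $\Lambda\le\nu_+$, then (i) holds.

In all other cases $\Lambda>\nu_+$, and $\lambda\,d\Psi/\Lambda$ takes values in a fixed compact subset of $\RR^n\setminus\cS$; when all $m_a$ vanish this follows from Lemma~\ref{lem:arcs}(iv). Choose $\beta\in\CI_c(\RR^n\setminus\cS)$ equal to $1$ near that set. We have $\mu\le\nu\le\Lambda^\delta$ for a fixed $\delta<1$. By non-stationary phase, $(1-\beta(D/\Lambda))\pi h$ is negligible. Proposition~\ref{prop:feynman} now gives (ii), where we pass from $L^2$ bounds to uniform bounds by interpolation and Sobolev embedding.
\end{proof}

\subsection{One step of the iteration}
Each step leaves over a small part of the metric, to be supplied by the mean square of the next family of waves. The inductive condition is
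\begin{equation}\label{eq:induction}
\|g-\Phi(f)-\ep^2R_{\mu,k}(f)\|_{L^\infty(B)}\le\ep^{2.05},\qquad\ep=\mu^{-k}.
\end{equation}

\begin{prop}\label{prop:step}
There is $k_*$ with the following property. Let $g$ range over a bounded set of symmetric tensors in $\CI(B)$. Let $k\ge k_*$ and $k'\in\{k,k+1\}$, and let $\mu\ge\mu_*(k)$, a threshold depending on $k$ and on this set. Put $\mu'=\mu^{12/5}$. Suppose that $f$ is $\mu$-admissible, $\|f-f_0\|_{C^{k_0+2}}\le c_1/2$, and \eqref{eq:induction} holds. Then there is a $\mu'$-admissible $f'$ which satisfies \eqref{eq:induction} with parameters $(\mu',k')$, and
\begin{equation}\label{eq:increment}
\|f'-f\|_{L^\infty(\RR^n)}\le\ep^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
Put $\ep'=(\mu')^{-k'}$, so that $\ep^{2.4}\mu^{-2.4}\le\ep'\le\ep^{2.4}$. We construct a real $u$, of weight $1$ and bandwidth $\lambda$, for which
\[
\mathcal E(u)=g-(\ep')^2R_{\mu',k'}(f)-\Phi(f+u)
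\]
is negligible.

The tensor inside the norm in \eqref{eq:induction} is $O_\mu(1)$, by \eqref{eq:R-bound}. Interpolating with \eqref{eq:induction}, we see that it is $O_\mu(\ep^{2.04})$. So is $(\ep')^2R_{\mu',k'}(f)$. Begin with $u_c=\ep u[\chi]$. By \eqref{eq:quadratic} and \eqref{eq:kernel}, up to a negligible error $\mathcal E(u_c)$ consists of a term of degree $0$ and weight $2.04$, and of terms of degree $2$ and weight $2$ whose phases do not cancel. Remove the latter by Lemma~\ref{lem:products}(ii). This creates errors of weight at least $3$. Here and below, terms occur in conjugate pairs, and we choose conjugate corrections for them.

We have now reached the following situation, with $w=2.04$.
\begin{itemize}
\item $\mathcal E(u)$ is a sum of negligible functions and of terms of degree $d\le4$ and weight at least $\max(d,w)$.
\item $u-u_c$ is a sum of terms of degree $d\le3$ and weight at least $\max(d,1.04)$, and of functions of weight at least $4$ and bandwidth $\lambda$.
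\end{itemize}
Let $\nu$ be the common amplitude bandwidth of the terms. We show how to increase $w$ by $0.04$, at the cost of replacing $\nu$ by $(\nu_+)_+$.

Apply Lemma~\ref{lem:products} to each term of $\mathcal E(u)$. The terms in case (ii) are removed by adding the corresponding solutions to $u$. Those in case (i) add up to a real tensor $h$ of weight $w$ and bandwidth $\nu_+$. Take $u_0$ and $s$ from Proposition~\ref{prop:slow}, and add $u_0+u_s$ to $u$, where $u_s=(2\ep)^{-1}u[s]$. The function $u_s$ is a sum of terms of degree $1$ and weight $w-1\ge1.04$. By \eqref{eq:kernel}, $L_fu_s$ is negligible. Moreover,
\[
2\,du_c\cdot du_s=du[\chi]\cdot du[s]
\]
is the sum of $\cR[s]$ and of terms of degree $2$ and weight $w$ whose phases do not cancel. Remove these by Lemma~\ref{lem:products}(ii) as well.

All the old errors have now been cancelled, up to negligible ones. By \eqref{eq:quadratic}, the new errors are products of two kinds. The first is a product of $du_c$ with the differential of a new correction other than $u_s$, and has weight at least $w+1$. The second is a product of the differentials of two corrections, at least one of them new, and has weight at least $(w-1)+1.04$. In a product of terms the weight is still at least the degree, so terms of degree five or more are negligible. A product involving one of the functions of weight $4$ is also negligible, as the other factor has weight at least $1$. Both properties therefore hold with $w+0.04$.

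After $74$ repetitions we have $w=5$, so $\mathcal E(u)$ is negligible. The amplitude bandwidth stays below $\mu^{1.01}$. The number of repetitions does not depend on $k$, so neither do the exponents $C$.

Set $f'=f+S_{\mu'}Eu$. Since $u=O_\lambda(\ep\mu^C)$ and $\lambda/\mu'=\mu^{-1/15}$, the difference $\Phi(f')-\Phi(f+u)$ is negligible. If $k_*$ and then $\mu_*(k)$ are large, \eqref{eq:increment} holds, and $f'$ is $\mu'$-admissible by Bernstein's inequality. By \eqref{eq:R-lip} with parameters $(\mu',k')$,
\[
(\ep')^2\big|R_{\mu',k'}(f')-R_{\mu',k'}(f)\big|=O(\ep^{5.3}\mu^C).
\]
Hence $g-\Phi(f')-(\ep')^2R_{\mu',k'}(f')=O(\ep^5\mu^C)$ on $B$. On the other hand $(\ep')^{2.05}\ge\ep^{4.92}\mu^{-5}$. This gives \eqref{eq:induction} for $f'$, once $0.08k_*>C+6$ and $\mu_*(k)$ is large.
\end{proof}

\subsection{Construction of the embedding}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
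Choose linear coordinates with $g(0)=g_E$. It suffices to embed, near $0$, one of the rescaled metrics $g^z_{ij}(x)=g_{ij}(zx)$. For small $z>0$ these form a bounded set in $\CI(B)$, and they converge to $g_E$ as $z\to0$.

We first arrange \eqref{eq:induction} with $k=k_*$ and $\mu$ large. Since $f_0$ is analytic, the phases and the solutions of the transport equations for $f_0$ are analytic in $x$ near $0$, uniformly in $t$. Thus $R=R_{\mu,k_*}(f_0)$ is bounded in $\CI(B)$, and has a bounded holomorphic extension to a fixed complex neighborhood of $0$, uniformly in $\mu$. Solve $PY=\pi R$ near $0$ by the linear Cauchy--Kovalevskaya theorem, with zero data on a non-characteristic hyperplane. Using \eqref{eq:reduction} and a cutoff, we obtain $u_*$, bounded in $\CI_c(B)$ uniformly in $\mu$, such that $L_{f_0}u_*=R$ near $0$. Put
\[
\tilde g=g^z+\ep^2(R-L_{f_0}u_*),\qquad f_1=f_0-\ep^2S_\mu u_*.
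\]
Then $\tilde g=g^z$ near $0$, and $\tilde g$ lies in a bounded subset of $\CI(B)$ independent of $\mu$ and $z$. Choose $z=z(\mu)$ so that $|g^z-g_E|\le\ep^3$ on $B$. By \eqref{eq:quadratic} and \eqref{eq:R-lip},
\[
\tilde g-\Phi(f_1)-\ep^2R_{\mu,k_*}(f_1)=O(\ep^3)+O(\ep^4\mu^C).
\]
So \eqref{eq:induction} holds for $\tilde g$ and $f_1$, with $k_1=k_*$ and any sufficiently large $\mu_1\ge\mu_*(k_*)$, provided $k_*$ was chosen large.

Now apply Proposition~\ref{prop:step} repeatedly, with $\mu_{q+1}=\mu_q^{12/5}$. Take $k_{q+1}=k_q+1$ if $\mu_{q+1}\ge\mu_*(k_q+1)$, and $k_{q+1}=k_q$ otherwise. Then $\mu_q\ge\mu_*(k_q)$ for all $q$, and $k_q\to\infty$. By \eqref{eq:increment} and Bernstein's inequality,
\[
\|f_{q+1}-f_q\|_{C^m}\le C_m\,\mu_q^{12m/5-k_q/2}.
\]
For $m=k_0+2$, with $k_*$ and $\mu_1$ large, these bounds keep $\|f_q-f_0\|_{C^{k_0+2}}$ below $c_1/2$. So the iteration continues indefinitely. Since $k_q\to\infty$, the bounds are summable for every $m$, and $f_q$ converges in $\CI(B)$ to a map $f$.

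It remains to check that $\ep_q^2R_{\mu_q,k_q}(f_q)\to0$, where $\ep_q=\mu_q^{-k_q}$. By \eqref{eq:R-bound}, $|R_{\mu,k}(f)|$ is bounded by a constant depending only on $k$, and we may assume that $\mu_*(k)$ exceeds this constant. The tensor in question is then at most $\mu_q^{1-2k_q}$. Passing to the limit in \eqref{eq:induction} gives $\Phi(f)=\tilde g$ on $B$. Near $0$ we thus have $\Phi(f)=g^z$. In particular $f$ is an immersion there, and so an embedding of a smaller neighborhood.
\end{proof}

\end{document}
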